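\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hg}{\mathcal{H}_g}
\newcommand{\hh}{\mathcal{H}_2}
\newcommand{\bd}{\partial}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\wF}{\widetilde F}

\title{Stable and Purely Pseudo-Anosov Subgroups of Higher Genus Handlebody Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every handlebody group of sufficiently large genus contains a convex cocompact closed surface subgroup, as well as a finitely generated, free, purely pseudo-Anosov subgroup that is not convex cocompact. The second result answers a question of Kent-Leininger, and neither kind of subgroup exists in genus two. Both come from a single construction, which virtually embeds any graph product of finite groups over a pentagon as a convex cocompact subgroup of a handlebody group. We also obtain finitely generated purely pseudo-Anosov subgroups that are not finitely presented, and Menger curves in the Morse boundary.
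\end{abstract}

\maketitle

\section{Introduction}

In a mapping class group, the convex cocompact subgroups of Farb and Mosher \cite{FM} play the role of the quasiconvex subgroups of a hyperbolic group. They are the finitely generated subgroups whose orbits in the curve graph are quasi-isometrically embedded \cite{Ham,KL}, and Durham and Taylor \cite{DT} identified them with the stable subgroups. Such a subgroup is purely pseudo-Anosov, meaning that each of its infinite order elements is pseudo-Anosov. Farb and Mosher asked whether the converse holds for finitely generated free subgroups, and whether a convex cocompact subgroup can fail to be virtually free \cite[Questions 1.5, 1.7, 1.9]{FM}.

We study these questions inside the handlebody group $\hg\leq MCG(\bd V_g)$, which consists of the mapping classes that extend over a genus $g$ handlebody $V_g$. Kent and Leininger asked whether every finitely generated, purely pseudo-Anosov subgroup of $\hg$ is convex cocompact \cite[Question 5 of the arXiv version]{KL}. In genus two both problems are settled. Chesser \cite{Che} proved that stable subgroups of $\hh$ are virtually free, and Chesser and Leininger \cite{CL} proved that finitely generated, purely pseudo-Anosov subgroups of $\hh$ are convex cocompact. We show that both statements fail in every sufficiently large genus.

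By a \emph{pentagon group} we mean a graph product of five nontrivial finite groups over a cycle of length five.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a pentagon group. For all sufficiently large $g$, some finite index subgroup of $\Gamma$ is isomorphic to a subgroup of $\hg$ that is convex cocompact in $MCG(\bd V_g)$, and hence stable in $\hg$.
\end{theorem}

The reflection group of a right-angled hyperbolic pentagon is a pentagon group, so $\hg$ contains stable closed surface subgroups. Larger vertex groups lead to a negative answer to the question of Kent and Leininger.

\begin{theorem}\label{thm:KL}
For all sufficiently large $g$, the group $\hg$ contains
\begin{enumerate}
\item a finitely generated, free, purely pseudo-Anosov subgroup that is not convex cocompact, and
\item a finitely generated, purely pseudo-Anosov subgroup that is not finitely presented.
\end{enumerate}
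\end{theorem}

Theorem \ref{thm:KL} contrasts with a series of results in which finitely generated, purely pseudo-Anosov subgroups of a given group were shown to be convex cocompact.
\begin{enumerate}
\item Kent, Leininger, and Schleimer \cite{KLS} prove this for point-pushing subgroups.
\item Dowdall, Kent, and Leininger \cite{DKL} and Leininger and Russell \cite{LR} prove it for fibered three-manifold groups.
\item Koberda, Mangahas, and Taylor \cite{KMT} prove it for suitably embedded right-angled Artin groups.
\item Tshishiku \cite{Tsh} proves it for the genus two Goeritz group.
\end{enumerate}

The closest predecessor of Theorem \ref{thm:main} is the construction by Kent and Leininger \cite{KLat} of purely pseudo-Anosov surface subgroups of mapping class groups. That paper leaves their convex cocompactness open and does not address extension over a handlebody. Recent related work includes the hierarchically hyperbolic surface-by-surface groups of Dowdall, Durham, Leininger, Russell, and Sisto \cite{DDLRS}, and Wan's construction of a largest acylindrical action of $\hg$ \cite{Wan}.

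\subsection{Methodology}

The genus two theorems rest on an action of $\hh$ on a tree, found by Hamenst\"adt and Hensel \cite{HH}. Our approach is instead to build a family of handlebodies by hand.

We start with a surface tiled by pentagons whose edges have five colors, each color forming a forest. An element of the $i$th vertex group of $\Gamma$ cuts the surface along the $i$th forest and reglues it in a different way. A neighborhood of a tree is a disk, so the old and new surfaces are canonically identified, much as marked graphs are identified by forest collapses in Outer space \cite{CV}. The surfaces we use are dihedral covers of a sphere with six branch points, of the kind studied in \cite{Ell}.

Removing a disk and multiplying by an interval gives a family of handlebodies, but its monodromy fixes the boundary of the disk. The main point of the construction is to get rid of this invariant curve. We remove two disks, pass to a cyclic cover, double along the preimage of one boundary circle, and fold up the two copies of the other by two \emph{different} reflections. Each resulting surface bounds an interval bundle. Regluing preserves the handlebody, but changes its interval bundle structure.

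Finally we show that every curve is stretched exponentially along every geodesic of $\Gamma$, in at least one direction. Long monochromatic segments play the part that legal segments play in the theory of train tracks \cite{BFH}. Theorem \ref{thm:KL} then follows by taking kernels of maps to $\Z$. The idea of obstructing convex cocompactness by means of a large normalizer appears in \cite{KLat}, where it is also credited to Wright.

\subsection{Outline of the paper}

Section \ref{sec:back} contains background. In Section \ref{sec:model} we construct a homomorphism from a finite index subgroup of $\Gamma$ to $\hg$. Section \ref{sec:geom} gives uniform estimates for the tiled surfaces, and Section \ref{sec:growth} uses them to prove Theorem \ref{thm:main}. Theorem \ref{thm:KL} and other applications are in Section \ref{sec:app}, and Section \ref{sec:low} records what remains open.

\section{Background}\label{sec:back}

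\subsection{Convex cocompactness and stability}

A finitely generated subgroup is \emph{stable} if it is undistorted and any two quasi-geodesics with common endpoints in the subgroup stay close, with a bound depending only on their constants. By \cite{DT} and Aougab, Durham, and Taylor \cite[Theorem 1.6]{ADT}, a subgroup of $\hg$ that is convex cocompact in $MCG(\bd V_g)$ is stable in $\hg$. We will verify convex cocompactness with the following criterion of Bestvina, Bromberg, Kent, and Leininger.

\begin{theorem}[\cite{BBKL}]\label{thm:BBKL}
A finitely generated subgroup of a mapping class group is convex cocompact if and only if it is undistorted and purely pseudo-Anosov.
\end{theorem}

\subsection{Pentagon groups}\label{subsec:pent}

Elements of $\Z/5$ are called \emph{colors}. The color $i$ is \emph{adjacent} to $i\pm1$ and \emph{commutes} with $i\pm2$. Fix nontrivial finite groups $A_0,\dots,A_4$, and let $\Gamma$ be their free product modulo the relations $[A_i,A_{i+2}]=1$. This group is hyperbolic. It acts properly and cocompactly on a $\operatorname{CAT}(-1)$ complex of right-angled pentagons, whose faces, edges, and vertices are the cosets of $1$, of the $A_i$, and of the $A_i\times A_{i+2}$ \cite{Bou,Dav}. In particular, the kernel of $\Gamma\to\prod A_i$ is torsion-free.

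A \emph{letter} of color $i$ is a nontrivial element $a\in A_i$, and the passage from $v\in\Gamma$ to $va$ is an \emph{$i$-move}. Let $|v|$ be the least number of letters with product $v$.

\begin{lemma}\label{lem:normal}
For each $v\in\Gamma$ there is $n\geq |v|/2$ with the following property. Given $1\leq j_0\leq n-6$, we can write $v=a_1b_1\cdots a_nb_n$, where $a_j$ is a letter of color $s_j$, consecutive $s_j$ are adjacent, and $b_j$ is a product of at most two letters whose colors commute with $s_j$. Moreover, for some $j$ with $j_0<j<j_0+6$, one of the following holds:
\begin{enumerate}
\item[(A)] $b_j=1$ and $s_{j-1}\neq s_{j+1}$;
\item[(B)] $b_j=b_{j+1}=1$, $s_{j-1}=s_{j+1}$, and $s_j=s_{j+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a shortest word for $v$. Define the height of a letter as the greatest length of a subsequence ending at that letter in which consecutive colors are adjacent. Two letters of the same color are separated by a letter of adjacent color. Hence letters of equal height have commuting colors, so there are at most two of them, and the word can be sorted by height using the relations of $\Gamma$. Let $n$ be the greatest height, and let $a_1,\dots,a_n$ be a subsequence realizing it. This gives an expression in which each $b_j$ is trivial or a single letter.

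Suppose that $s_{j-1}\neq s_{j+1}$ for some $j_0<j<j_0+6$. If $b_j\neq 1$, then its color commutes with one of $s_{j\pm1}$. We absorb it into $b_{j-1}$ or $b_{j+1}$ and obtain (A).

Otherwise $s_{j_0},\dots,s_{j_0+6}$ alternate between two colors. Let $w$ be the color commuting with both, and consider the four indices $j_0+2\leq j\leq j_0+5$. If some such $b_j$ is a letter of color other than $w$, then its color is adjacent to $s_{j\pm1}$. Exchanging $a_j$ and $b_j$ returns us to the previous case. If not, then at most one of these four $b_j$ is nontrivial, because the word is shortest, and (B) holds.
\end{proof}

\subsection{Planar topology}\label{subsec:planar}

We use three standard facts.

First, suppose the corners of a finite $2$-complex $R$ are assigned angles. Give a face the curvature $2\pi-\sum(\pi-\angle)$ and a vertex the curvature $2\pi-\pi\chi(\mathrm{link})-\sum\angle$. The combinatorial Gauss-Bonnet theorem \cite{MW} says that the total curvature is $2\pi\chi(R)$.

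Second, let $X,Y$ be closed subsets of the plane with discrete intersection. Let $\alpha$ and $\beta$ be paths with the same endpoints, missing $Y$ and $X$ respectively. If the loop $\alpha\cup\beta$ has even winding number about every point of $X\cap Y$, then the endpoints are joined by a path missing $X\cup Y$. This is \emph{Alexander's lemma}, a consequence of the Mayer-Vietoris sequence mod $2$.

Third, in a cellulated closed orientable surface of genus at least two, a shortest closed edge path homotopic to an essential simple closed curve lifts to a geodesic in the $1$-skeleton of the universal cover. Indeed, a closed path winding $n$ times around the annular cover decomposes into embedded cycles and backtracks, and at least $n$ of the cycles are essential.

\section{A Family of Handlebodies}\label{sec:model}

\subsection{Surfaces tiled by pentagons}

Let $n$ be odd, and let $\lambda=(\lambda_0,\dots,\lambda_4)\in(\Z/n)^5$ be such that
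\begin{equation}\label{eq:units}
\lambda_0,\quad \lambda_2,\quad \lambda_4,\quad \lambda_1-\lambda_3,\quad \lambda_4\pm\lambda_2
\end{equation}
are units. Define permutations of $\Omega=\{\pm1\}\times\Z/n$ by
\begin{align*}
f_0(e,x)&=(-e,\,x+e\lambda_0), & f_1(e,x)&=(-e,\,\lambda_1-x), & f_2(e,x)&=(e,\,x+\lambda_2),\\
f_3(e,x)&=(e,\,\lambda_3-x), & f_4(e,x)&=(e,\,x+e\lambda_4).
\end{align*}
Take a pentagon with sides colored $0,\dots,4$ in cyclic order, and take a white and a black copy of it for each $\omega\in\Omega$. Glue side $i$ of the white pentagon $\omega$ to side $i$ of the black pentagon $f_i\omega$ by the identity. Orienting the white and black pentagons oppositely, we get a closed oriented surface $S(n,\lambda)$.

\begin{lemma}\label{lem:base}
The surface $S(n,\lambda)$ is connected and has Euler characteristic $3-n$. Its edges of color $i$ form one embedded path if $i\neq3$, and two disjoint paths, distinguished by the sign $e$, if $i=3$. Each component of the complement of the edges of colors $s$ and $s+1$ is an open disk, made of the pentagons bordering one path of color $s+3$.
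\end{lemma}

\begin{proof}
The vertices between sides $i$ and $i+1$ correspond to the orbits of $r_i=f_i^{-1}f_{i+1}$. We compute as follows.
\[
\begin{array}{c|c|c}
i & r_i(e,x) & (r_{i-1}r_i)^2(e,x)\\ \hline
0 & (e,\ \lambda_1-e\lambda_0-x) & (e,\ x-2e\lambda_4)\\
1 & (-e,\ \lambda_1-\lambda_2-x) & (e,\ x+2\lambda_2)\\
2 & (e,\ \lambda_3-\lambda_2-x) & (e,\ x+2\lambda_1-2\lambda_3)\\
3 & (e,\ \lambda_3-e\lambda_4-x) & (e,\ x+2e\lambda_4-2\lambda_2)\\
4 & (-e,\ x+e\lambda_0+e\lambda_4) & (e,\ x+2e\lambda_0)
\end{array}
\]
Every $r_i$ is an involution. Each of $r_0,r_2,r_3$ has one fixed point for each $e$, and $r_1,r_4$ have none. So there are $5n+3$ vertices, $10n$ edges, and $4n$ faces.

Index the edges of color $i$ by their white pentagons. They form a graph of valence at most two, whose components are the orbits of $\langle r_{i-1},r_i\rangle$. By \eqref{eq:units} and the last column, there is one orbit if $i\neq 3$ and one for each $e$ if $i=3$. Each orbit contains a fixed point of $r_{i-1}$ or $r_i$, so each component is a path. Finally, the complement of sides $s$ and $s+1$ in a pentagon is a collar of side $s+3$. These collars assemble into open regular neighborhoods of the paths of color $s+3$.
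\end{proof}

The six vertices of valence two are called \emph{tips}. They are the endpoints of the paths. Every other vertex is a \emph{crossing} of two paths of adjacent colors.

\subsection{Generic parameters}

Let $\lambda^*=(1,0,1,1,2)\in(\Z/5)^5$, so that $S_*=S(5,\lambda^*)$ has genus two. For a prime $p>5$, choose \emph{parameters} in $\Z/5p$: an element $\lambda_i(a)\equiv\lambda_i^*\pmod 5$ for each $i$ and each $a\in A_i$, and two elements $\xi_1,\xi_2\equiv0\pmod 5$. We require the parameters to be \emph{$M$-generic}, meaning that they satisfy no nontrivial linear relation mod $p$ with integer coefficients of absolute value at most $M$. Given $M\geq 1$, this can be arranged for all large $p$, using distinct powers of $2M+1$. For $\ba=(a_i)\in\prod A_i$, put
\[ S_\ba=S\big(5p,(\lambda_0(a_0),\dots,\lambda_4(a_4))\big). \]
The \emph{label} of a tip of $S_\ba$ between sides $i$ and $i+1$ is the pair of parameters $\{\lambda_i(a_i),\lambda_{i+1}(a_{i+1})\}$.

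\begin{lemma}\label{lem:generic}
Given $L$, the following hold when $M$ is large. Here a \emph{word} is a composition of at most $L$ maps $f_i^{\pm1}$, each defined using any one of the parameters $\lambda_i(a)$.
\begin{enumerate}
\item If a word takes a pentagon at a tip of $S_\ba$ to a pentagon at a tip of $S_{\ba'}$, then these tips have the same label, and the word uses each parameter outside the label an even number of times.
\item No word takes $(1,\xi_1)$ or $(1,\xi_2)$ to the other, or to a pentagon at a tip.
\item Two subpaths of $S_\ba$ of adjacent colors and of length at most $L$ have at most $16$ common vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $f_i^{\pm1}$ has the form $x\mapsto\pm x\pm\lambda_i$ in the second coordinate. A pentagon at a tip between sides $i$ and $i+1$ has $2x=\pm\lambda_i\pm\lambda_{i+1}$. Comparing coefficients gives (1) and (2).

By the table above, the white pentagons meeting a subpath of color $i$ lie in four progressions of bounded length, each having constant $e$. The common differences are nonzero combinations of $\lambda_{i-1}$ and $\lambda_{i+1}$. For color $i+1$ they involve only $\lambda_i$ and $\lambda_{i+2}$. So two progressions of adjacent colors share at most one pentagon, which gives (3).
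\end{proof}

\subsection{The boundary surfaces}\label{subsec:F}

Fix a power of two $m\geq2\max|A_i|$, and for $i=0,1,3$ fix an injection $\nu$ of $A_i$ into the odd residues mod $m$. Also fix integers $0\leq k<d$. Their only purpose is to adjust the genus, and the reader may take $d=1$ and $k=0$ at first.

Choose a connected $d$-fold cover $\hat S_*\to S_*$. Pull it back along the branched cover $S_\ba\to S_*$ given by reduction mod $5$, to get an unbranched cover $\hat S_\ba\to S_\ba$. A pentagon of $\hat S_\ba$ is a pair of pentagons, one in $S_\ba$ and one in $\hat S_*$, with the same image in $S_*$. Thus the set of pentagons is independent of $\ba$, and the gluing of the sides of color $i$ depends only on $a_i$. By Lemma \ref{lem:base}, the preimage in $\hat S_\ba$ of a path of $\hat S_*$ is a single path. In particular $\hat S_\ba$ is connected.

Let $Q_0,\dots,Q_{d-1}$ be the lifts to $\hat S_*$ of the white pentagon $(1,0)$, and consider the white pentagons
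\[ P_\mu=((1,\xi_1),Q_0),\qquad P_h=((1,\xi_2),Q_0),\qquad P_j=((1,\xi_1),Q_j)\quad(1\leq j\leq k). \]
For every $\ba$, the pentagons $P_\mu$ and $P_h$ border the same five paths. No other two of these pentagons border a common path.

Subdivide all sides of $\hat S_\ba$ at their midpoints. Remove an open disk from the interior of each of $P_\mu$ and $P_h$, creating boundary circles $\mu$ and $h$. In each of these two pentagons, join the midpoint of side $i$ to the new circle by an edge of color $i$, for $i=0,1,3$. We call these edges \emph{tethers} and these midpoints \emph{roots}. The tethers are disjoint, except that those of colors $0$ and $1$ in $P_h$ end at a common point $y\in h$. Let $y'\in h$ be the end of the tether of color $3$. Then $h$ consists of two edges $h^+$ and $h^-$, which we orient from $y$ to $y'$. Lastly, join the center of each $P_j$ to a corner by a \emph{spoke}. Spokes and boundary edges have no color. Call the resulting cell complex $B_\ba$, and call its $2$-cells \emph{tiles}.

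A \emph{state} is a pair $(\ba,\phi)$, where $\phi$ is a $\Z/m$-valued flow on the non-boundary edges of $B_\ba$ with the following properties.
\begin{itemize}
\item Each spoke carries $1$ away from its center.
\item The tether of color $i$ in $P_h$ carries $\nu(a_i)$ towards $h$.
\item The tether of color $i$ in $P_\mu$ carries $\nu(a_i)$ away from $\mu$ if $i=1,3$, and $\nu(a_0)-k$ if $i=0$.
\item The flow is conserved at every interior vertex other than the centers.
\end{itemize}
Such flows exist because the total inflow equals the total outflow.

Given a state, take a copy of each tile for each $x\in\Z/m$, and glue so that crossing an oriented edge from left to right adds its flow to $x$. This gives a cyclic cover $\Sigma\to B_\ba$, fully ramified over the $k$ centers and unramified elsewhere. Write $h^\pm_x$ for the copies of $h^\pm$, and put $\theta=\nu(a_0)+\nu(a_1)$ and $\theta'=\nu(a_3)$. We name $h^\pm$ so that $h_x^+$ meets $h^-_{x+\theta}$ over $y$ and meets $h^-_{x-\theta'}$ over $y'$. As $\theta+\theta'$ is odd, the preimage of $h$ is a single circle, and $\Sigma$ is connected.

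Now take two copies $\Sigma_0,\Sigma_1$ of $\Sigma$. Glue them by the identity along the preimage of $\mu$, and in $\Sigma_\epsilon$ identify the oriented edges
\[ h^+_x\sim h^-_{\epsilon-x}\qquad (x\in\Z/m,\ \epsilon=0,1). \]
Call the result $F$. The last identification folds the circle over $h$ by a reflection. If the vertices over $y$ and $y'$ are indexed as the ends of $h_x^+$, then this reflection acts on them by
\begin{equation}\label{eq:fold}
x\mapsto\epsilon-\theta-x\qquad\text{and}\qquad x\mapsto \epsilon+\theta'-x,
\end{equation}
respectively.

Folding a boundary circle has the same effect as capping it with a disk. So if $\bar\Sigma$ is $\Sigma$ with the circle over $h$ capped, then $F$ is the double of $\bar\Sigma$, and it bounds the handlebody $V=\bar\Sigma\times[0,1]$. The genus of $V$ is
\begin{equation}\label{eq:genus}
g=1-\chi(\bar\Sigma)=m\big(d(5p-3)+2\big)+k(m-1).
\end{equation}

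A \emph{strand} of $F$ is a lift of one of the paths of $S_\ba$, and a \emph{segment} is a subpath of a strand. We keep the names tile, tether, root, tip, and crossing for lifts. For adjacent colors $s,t$, an \emph{$st$-face} is a component of the complement of the edges of colors $s$ and $t$.

\begin{lemma}\label{lem:trees}
In every state the following hold.
\begin{enumerate}
\item The edges of $F$ of color $i$ form a forest. Each of its components, called \emph{$i$-trees}, consists of at most $2m$ strands together with their tethers. Trees of commuting colors are disjoint.
\item Let $s,t$ be adjacent and let $w$ commute with both. Each $st$-face is simply connected and contains at most $2m$ strands of color $w$. Unless it has at most two tiles, each of its tiles is joined to one of these strands by a chain of at most three tiles.
\end{enumerate}
\end{lemma}

\begin{proof}
For any $z\in\Z/m$, consider the graph on $\Z/m$ joining $x$ to $z-x$ and to $z+1-x$, with loops omitted. It is a path, because the product of these involutions is transitive and one of them has a fixed point.

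(1) A strand without tethers is a component by itself. For $i=0,1,3$, the tethered path of $B_\ba$ and its two tethers form a tree meeting each of $\mu$ and $h$ once. After lifting and doubling along $\mu$ we have $m$ trees, each with one end over $h$ in each $\Sigma_\epsilon$. By \eqref{eq:fold}, the folds join them in the pattern of a path, so the result is a tree. The only tethers of different colors that meet have colors $0$ and $1$, which are adjacent.

(2) The faces of $\hat S_\ba$ are disks. Those not containing $P_\mu$ and $P_h$ contain at most one branch point, so they lift to disks. Consider the remaining face. At least one of $s,t$ lies in $\{0,1,3\}$, so each of $\mu$ and $h$ is joined to the boundary of this face by a tether of color $s$ or $t$.

If $\{s,t\}=\{0,1\}$, the tethers cut off one tile in each of $P_\mu$ and $P_h$. These give faces of $F$ that are disks with one or two tiles. In all cases, what is left is a disk meeting each of $\mu$ and $h$ in one open arc. Lifting and doubling gives $m$ disks, each with one arc over $h$ in each $\Sigma_\epsilon$. By \eqref{eq:fold} they are glued in the pattern of a path, and each of the two leftover arcs is folded onto itself. The result is a disk. The last assertion holds because each pentagon was divided into at most three tiles.
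\end{proof}

\subsection{The monodromy}

We let $a\in A_i$ act on states as follows. Replace $a_i$ by $a_ia$, keep the flow on all edges not of color $i$, and solve for the flow on the edges of color $i$.

There is a unique solution. The edges incident to a path of color $i$ in $\hat S_\ba$ are those incident to one boundary circle of the surface cut along color $i$, and this cut surface is independent of $a_i$. So the net flow into the path from these edges is unchanged. The net flow into it from its tethers is also unchanged. The total is therefore still zero, and on a tree this gives a unique solution.

Trees of commuting colors are disjoint, so the actions of $A_i$ and $A_{i+2}$ commute. Thus $\Gamma$ acts on the right on the finite set of states. Fix a base state and let $G\leq\Gamma$ be its stabilizer. It has finite index, and it is torsion-free because it maps trivially to $\prod A_i$. For $v\in\Gamma$, let $F_v$ be the surface associated to the translate of the base state by $v$.

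If $v$ and $v'$ differ by an $i$-move, then $F_v$ and $F_{v'}$ have the same tiles, and their gluings differ only along sides of color $i$. Cutting along the $i$-trees gives the same surface in both cases. So does collapsing each $i$-tree to a point:
\[ F_v\longrightarrow F_v/i=F_{v'}/i\longleftarrow F_{v'}. \]
Both maps are homotopy equivalences, so they determine an isotopy class of orientation preserving homeomorphisms $F_v\to F_{v'}$. It has a representative that is the identity outside small disk neighborhoods of the $i$-trees.

These classes compose correctly within a coset of $A_i$. They also compose correctly within a coset of $A_i\times A_{i+2}$, as one sees by collapsing the trees of both colors. Hence any sequence of moves from $1$ to $v$ gives the same class $\psi_v\colon F_1\to F_v$. For $v\in G$ we have $F_v=F_1$, and we obtain a homomorphism
\[ \rho\colon G\to MCG(F_1),\qquad \rho(v)=\psi_v^{-1}. \]

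\begin{prop}\label{prop:handlebody}
The image of $\rho$ lies in the handlebody group $\hg$.
\end{prop}

\begin{proof}
We show that the homeomorphism of an $i$-move extends to the handlebodies $\bar\Sigma\times[0,1]$ and $\bar\Sigma'\times[0,1]$. Note that $\Sigma$ and $\Sigma'$ become equal when cut along color $i$.

Suppose $i\in\{0,1,3\}$. In $\bar\Sigma$, the union of the cap and the $m$ tethered trees of color $i$ has a regular neighborhood that is a disk meeting $\bd\bar\Sigma$ in $m$ arcs. Its frontier consists of $m$ properly embedded arcs. These run parallel to the boundary of the cut surface, so they are the same arcs for $\bar\Sigma'$. The other trees of color $i$ lie in the interior. We can therefore add arcs, missing these trees, to get a single disjoint collection that cuts both $\bar\Sigma$ and $\bar\Sigma'$ into disks. If $i\in\{2,4\}$, we take any collection of arcs that misses the cap and the $i$-trees and cuts $\bar\Sigma$ into disks.

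The doubles of these arcs miss the $i$-trees, so the homeomorphism $F_v\to F_{v'}$ preserves them. In each of the two handlebodies they bound disks whose complement is a union of balls. We extend over the disks and then over the balls.
\end{proof}

\section{Geometry of the Tiled Surfaces}\label{sec:geom}

From now on, $C$ denotes a constant that depends only on $m$ and may change from line to line. We always take $M$ large. Let $\wF$ be the universal cover of one of the surfaces $F_v$, with the path metric on its $1$-skeleton. Valences and perimeters of tiles are at most $C$. By Lemma \ref{lem:trees}, trees and faces lift homeomorphically. A \emph{piece} is a single edge or a segment.

\subsection{An isoperimetric inequality}

\begin{lemma}\label{lem:iso}
Let $R$ be a finite set of tiles of $\wF$ whose boundary mod $2$ is a sum of $n$ pieces. Then $|R|\leq Cn$. Moreover, distinct strands of $\wF$ meet at most once.
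\end{lemma}

\begin{proof}
Cut $\wF$ along the strands and along the lifts of the tether of color $3$ in $P_\mu$, and call the resulting disks \emph{cells}. Assign the angle $\pi/2$ to corners at crossings and tips, and to the corners between these tethers and their strands. Assign $\pi$ to all other corners. The cells are then right-angled polygons with $5$, $14$, or $5m$ sides, so each has curvature at most $-\pi/2$.

A cell only partly contained in $R$ has one of the $n$ pieces in its interior. Discarding such cells changes both $|R|$ and the number of pieces by at most $Cn$. So we may assume $R$ is a union of cells. Let $R'$ be the union of $R$ and its bounded complementary components, so that $\chi(R')\geq0$.

Call a vertex other than a tip \emph{convex} if $R'$ has just one corner there and that corner is a right angle. Some piece ends at each convex vertex, so the number $n_0$ of convex vertices is at most $Cn$. The only other vertices of positive curvature are tips, which contribute $\pi/2$ for each corner of $R'$ they carry. By Lemma \ref{lem:generic}, a cell has at most one corner at a tip. If $n_1$ cells of $R'$ have no tip, then Gauss-Bonnet gives
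\begin{equation}\label{eq:GB}
4\chi(R')+n_1\leq n_0.
\end{equation}

Now suppose a cell of $R'$ has a tip between sides $i$ and $i+1$. By Lemma \ref{lem:generic}, the other three cells at its vertex between sides $i+2$ and $i+3$ have no tip. Either one of them lies in $R'$, or this vertex is convex. So at most $C(n_0+n_1)$ cells of $R'$ have a tip, and $|R|\leq Cn$.

Two strands meeting twice would bound a disk with at most two convex vertices, contrary to \eqref{eq:GB}.
\end{proof}

\begin{cor}\label{cor:hyp}
The $1$-skeleton of $\wF$ is $C$-hyperbolic, and the following hold.
\begin{enumerate}
\item A path that repeats no edge, consists of $n$ pieces, and has endpoints at distance $r$ has length at most $C(n+r)$. In particular, strands are uniform quasi-geodesics.
\item The set of points of one strand within $r$ of a different strand has diameter at most $C(r+1)$.
\end{enumerate}
\end{cor}

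\begin{proof}
Hyperbolicity follows from the linear isoperimetric inequality \cite[III.H.2]{BH}. For (1), close up the path with a geodesic, and let $R$ be the set of tiles bounded mod $2$ by this loop. Every edge of the path not on the geodesic borders a tile of $R$, and $|R|\leq C(n+r)$. For (2), apply the same argument to a loop made of a segment of each strand and two paths of length at most $r$.
\end{proof}

\subsection{Two gluings are transverse}

\begin{lemma}\label{lem:trans}
Given $L\geq1$, the following holds when $M$ is large. Let $v$ and $v'$ differ by an $i$-move, and let $b,b'$ be vertices on a boundary circle $Z$ of the surface cut along color $i$. If the images of $b$ and $b'$ are within $L$ of each other along their $i$-tree both in $F_v$ and in $F_{v'}$, then $d_Z(b,b')\leq8L$.
\end{lemma}

\begin{proof}
Collapsing tethers and projecting gives a map $b\mapsto\bar b$ from $Z$ to a boundary circle $\bar Z$ of $S_\ba$ cut along color $i$. The two gluings fold $\bar Z$ by reflections $\iota$ and $\iota'$, defined by different parameters $\lambda_i$ and $\lambda_i'$. The rotation $\iota\iota'$ changes the coordinate $x$ of a pentagon by $\pm(\lambda_i-\lambda_i')$, whereas a short walk along $\bar Z$ involves only $\lambda_{i\pm1}$. If such a walk preserves both $e$ and the white or black type of the pentagon, then it translates $x$ by a combination of $\lambda_{i\pm 1}$. By genericity, $\iota\iota'$ moves every point by more than $10L$.

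If $d(\bar b,\bar b')>L$, then the hypothesis puts $\bar b'$ within $L$ of both $\iota\bar b$ and $\iota'\bar b$, which is impossible. So $d(\bar b,\bar b')\leq L$. If the tree has no tethers, then $Z=\bar Z$ and we are done.

Otherwise let $z_1,z_2\in\bar Z$ be the midpoints of side $i$ of the white pentagons $(1,\xi_1)$ and $(1,\xi_2)$. By genericity, the six points $z_j,\iota z_j,\iota'z_j$ are pairwise more than $10L$ apart. Suppose $\bar b$ is more than $2L$ from $z_1$ and $z_2$. Then for at least one of the two gluings, the image of $b$ is more than $2L$ from every root of its tree. So $b$ and $b'$ border the same strand, no tether lies between them, and $d_Z(b,b')\leq L$.

In the remaining case, $b$ and $b'$ are within $3L+1$ of vertices $b_1,b_1'\in Z$ that both lie over $\mu$ or both lie over $h$. Distinct vertices of the tree over the same one of these circles are more than $10L$ apart in the tree, since a path between them must travel from one root of a strand to the other. Therefore $b_1$ and $b_1'$ have the same image in $F_v$, and also in $F_{v'}$.

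But no two distinct such vertices are identified by both gluings. Over $\mu$, the vertices on the two sides of the tethers are matched with a shift equal to the flow on the tether. Over $h$, each vertex of $Z$ is an end of exactly one folded edge $h^+_x$ in one $\Sigma_\epsilon$, and the matching is given by \eqref{eq:fold}. In either case the partner of every vertex changes when $\nu(a_i)$ changes. Thus $b_1=b_1'$, and $d_Z(b,b')\leq6L+2$.
\end{proof}

\section{Every Curve Grows}\label{sec:growth}

Let $c$ be an essential simple closed curve in $F_1$. Using $\psi_v$, we regard it as a curve in every $F_v$, and we also write $c$ for a corresponding deck transformation. Across an $i$-move we identify $\wF_v/i$ with $\wF_{v'}/i$, compatibly with $c$. This identifies the tiles, the $i$-trees, and the edges not of color $i$.

Let $\ell_v(c)$ be the length of a shortest closed edge path in $F_v$ homotopic to $c$, and let $\gamma_v\subset\wF_v$ be its $c$-invariant geodesic lift.

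For each coset $vA_i$, also choose a shortest representative of $c$ in $F_v/i$. It lifts to a $c$-invariant geodesic in $\wF_v/i$. Whenever this geodesic passes through a collapsed tree, insert the embedded path in the tree from the entry point to the exit point. We call the inserted paths \emph{runs}, and call the resulting line $\gamma_v^i\subset\wF_v$. It visits each $i$-tree at most once, and an $i$-move changes only its runs.

A subpath of $\gamma_v^i$ with $n$ edges not of color $i$ has endpoints at least $n$ apart, and consists of at most $C(n+1)$ pieces. By Corollary \ref{cor:hyp}, $\gamma_v^i$ is a uniform quasi-geodesic. So we can choose $D_0$, depending only on $m$, with two properties:
\begin{itemize}
\item every $\gamma_v^i$ is within Hausdorff distance $D_0$ of $\gamma_v$;
\item a segment whose endpoints are within $r$ of $\gamma_v$ lies within $D_0$ of $\gamma_v$, apart from its first and last $C(r+1)$ edges.
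\end{itemize}

Let $K$ be a constant depending only on $m$, to be chosen in Lemma \ref{lem:growth}. Define $N_i(v)$ to be the number of $\langle c\rangle$-orbits of $i$-trees that contain a segment of length $K$ lying within $D_0$ of $\gamma_v$. Then
\begin{equation}\label{eq:N}
N_i(v)\leq C\,\ell_v(c).
\end{equation}
By Lemma \ref{lem:trees}, there is $K_1=CK$ such that any tree containing a run longer than $K_1$ is counted by $N_i(v)$.

\subsection{Long segments multiply}

\begin{lemma}\label{lem:cross}
For each $D$ there is $E=E(D,m)$ with the following property. Let $\sigma$ and $\tau$ be segments crossing at $o$, each extending at least $E$ in both directions from $o$. If $\sigma$ lies within $D$ of $\gamma_v$, then for every color $i$ and each side of $\tau$, some edge of $\gamma_v^i$ arrives at $\tau$ from that side, within $E$ of $o$ along $\tau$.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:hyp}, $\sigma$ contains a subsegment centered at $o$, of length bounded in terms of $D$ and $m$, whose endpoints are more than $D+D_0$ from $\tau$. Join these endpoints to $\gamma_v^i$ by shortest paths, which miss $\tau$, and close up along $\gamma^i_v$. By Lemma \ref{lem:iso}, this loop bounds mod $2$ a set $R$ of tiles within bounded distance of $o$.

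For $E$ large, a walk alongside $\tau$ from distance $E$ before $o$ to distance $E$ after $o$ begins and ends outside $R$. So it crosses the loop an even number of times. It crosses $\sigma$ exactly once, since strands meet at most once. Hence it crosses $\gamma_v^i$.
\end{proof}

\begin{lemma}\label{lem:commute}
For each $D$ there is $D'=D'(D,m)$ such that the following holds when $M$ is large. Let $\sigma$ be a segment of color $s$ within $D$ of $\gamma_v$, and let $u$ commute with $s$. Then each vertex of $\sigma$, apart from those within $D'$ of its ends, is joined to $\gamma_v^u$ by a path of length at most $D'$ that misses all $u$-trees. Consequently, after a $u$-move to $v'$, these vertices lie within $D'+D_0$ of $\gamma_{v'}$.
\end{lemma}

\begin{proof}
One of the colors $s\pm1$, say $r$, commutes with $u$. Every fourth vertex of $\sigma$ lies on a strand of color $r$. The paths of color $r$ in $S_\ba$ have at most four tips. So by Lemma \ref{lem:generic}(3), among any $65$ consecutive such vertices there is one at which the strand of color $r$ extends at least $E$ in both directions. Walk along $\sigma$ to such a vertex, and then along that strand until it meets $\gamma_v^u$, as it must by Lemma \ref{lem:cross}. This path has colors $s$ and $r$, so it misses the $u$-trees and is unaffected by a $u$-move.
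\end{proof}

\begin{lemma}\label{lem:growth}
There is $K$, depending only on $m$, such that the following holds when $M$ is large. Let $s$ and $t$ be adjacent colors. Suppose $v'$ is obtained from $v$ by at most two moves whose colors commute with $s$, and $v''$ is obtained from $v'$ by a $t$-move. Then $N_t(v'')\geq2N_s(v)$.
\end{lemma}

\begin{proof}
Choose one tree in each orbit counted by $N_s(v)$. By Lemma \ref{lem:commute}, each contains a segment $\sigma$ of length between $K-C$ and $K$ that lies within some $D=D(m)$ of $\gamma_{v'}$. Let $E=E(D,m)$, take $K$ large enough that $K_1\geq2E$, and put $L=8K_1+E+1$.

Consider the crossings $o$ of $\sigma$ with strands $\tau$ of color $t$ in $\wF_{v'}$, at least $E$ from the ends of $\sigma$. Call $o$ \emph{good} if $\tau$ has no tip or root within $L$ of $o$ along $\tau$. The crossings that are not good project into at most six subpaths of $S_\ba$ of length at most $2L$. By Lemma \ref{lem:generic}(3) there are at most $96$ of them on $\sigma$, once $M$ is large in terms of $K$. So $\sigma$ has at least $K/4-C$ good crossings.

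Let $o$ be good. By Lemma \ref{lem:cross}, $\gamma^t_{v'}$ has edges arriving at $\tau$ from opposite sides within $E$ of $o$. These edges do not have color $t$, so they are the edges by which $\gamma^t_{v'}$ enters and leaves the tree containing $\tau$. The run between them has length at most $2E\leq K_1$. On the boundary circle of the cut surface, however, their endpoints are at least $L-E>8K_1$ apart. By Lemma \ref{lem:trans}, the corresponding run of $\gamma^t_{v''}$ is longer than $K_1$. This tree is therefore counted by $N_t(v'')$.

The good crossings on the chosen segments lie in distinct $\langle c\rangle$-orbits. Each is within $E$ of the point where $\gamma^t_{v'}$ enters its $t$-tree, so each orbit of $t$-trees arises from at most $C$ of them. Thus $N_t(v'')\geq N_s(v)(K/4-C)/C$, and a large $K$ gives the result.
\end{proof}

We now fix this value of $K$.

\subsection{Long segments appear}

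\begin{lemma}\label{lem:start}
The following holds for every $c$ when $M$ is large. Let $v_0,\dots,v_n$ be joined by moves of colors $s_1,\dots,s_n$, with consecutive colors adjacent. Suppose that either
\begin{enumerate}
\item[(A)] $n=3$ and $s_1\neq s_3$, or
\item[(B)] $n=4$, $s_1=s_3$, and $s_2=s_4$.
\end{enumerate}
Then $N_{s_1}(v_0)>0$ or $N_{s_n}(v_n)>0$.
\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples with $M\to\infty$. Here the curve, the parameters, and $p,d,k$ may all vary. Passing to subsequences as needed, we may assume that each quantity we consider is either \emph{bounded} or \emph{large}, meaning that it tends to infinity. Sets at bounded distance are \emph{near} each other, and otherwise they are \emph{far}. We say $\gamma_v$ \emph{follows} a segment if the segment has large length and lies within $D_0$ of $\gamma_v$. If the segment has color $i$, this implies $N_i(v)>0$.

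Applying Lemma \ref{lem:growth} forwards and backwards, we find that
\[ N_{s_j}(v_{j-1})=N_{s_j}(v_j)=0\qquad\text{for all } j. \]
Fix $v=v_j$ with $0<j<n$, write $\{s,t\}=\{s_j,s_{j+1}\}$, and let $w$ commute with $s$ and $t$. Then $\gamma_v$ follows no segment of color $s$ or $t$. By Lemma \ref{lem:trans}, the two ends of each run of $\gamma_v^t$ are within $8K_1$ on the boundary circle of the cut surface. So we can push $\gamma_v^t$ off the $t$-trees, obtaining a quasi-geodesic $\eta^t$ that has bounded constants, stays near $\gamma_v$, and misses every $t$-tree. Define $\eta^s$ in the same way.

\medskip
\noindent\textbf{Claim.} \emph{Let $P$ be near $\gamma_v$ and far from all tips of strands of colors $s$ and $t$. Then $\gamma_v$ follows two segments of color $w$ that lie in the same $st$-face, one far before $P$ and one far after $P$.}
\medskip

Choose $P^-$ and $P^+$ on $\eta^t$, on either side of $P$, at a distance that is large but grows much more slowly than the distance from $P$ to these tips. Choose them outside the lifts of the tile of $P_h$ between the tethers of colors $0$ and $1$. Let $\alpha$ be the part of $\eta^t$ between them. Let $\beta$ join them along $\eta^s$, with a connecting path of bounded length at each end. We put both paths in general position. By Lemma \ref{lem:iso}, $\alpha\cup\beta$ lies in the interior of a disk $\Delta$ containing none of these tips.

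Let $Y$ be the union of all $t$-trees, and let $X$ be the union of the $s$-trees that miss $\beta$. We check that $\alpha\cup\beta$ has even winding number about each $o\in X\cap Y$. This is clear unless $o$ is in the interior of $\Delta$.

Suppose $o$ is a crossing. The two strands through $o$ meet only there, and they leave $\Delta$ in all four directions. The resulting two arcs cut $\Delta$ into quadrants. The path $\alpha$ misses one arc and $\beta$ misses the other. So both miss the quadrant opposite to the one containing $P^-$, and the winding number about $o$ is zero.

Otherwise $\{s,t\}=\{0,1\}$ and $o$ lies over $y$. Then $o$ is a corner of a tile between two tethers. The boundary of this tile consists of an arc in $X$ and an arc in $Y$, both joining $o$ to a crossing $o'$. The path $\alpha$ starts and ends outside the tile and misses $Y$, so it crosses the arc in $X$ an even number of times. The path $\beta$ misses this arc. Hence the winding numbers about $o$ and $o'$ have the same parity.

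By Alexander's lemma, $P^-$ and $P^+$ are joined by a path missing $X\cup Y$. Every $s$-tree not in $X$ passes near $P^-$ or near $P^+$. So there is a single $st$-face whose closure is joined to each of $P^\pm$ by a path, possibly trivial, in an $s$-tree followed by a bounded path.

By Lemma \ref{lem:trees}, $P^-$ and $P^+$ are therefore joined by a bounded number of pieces. Each is an edge, a segment of color $s$, or a segment of color $w$ in this face. By hyperbolicity, the part of $\gamma_v$ between $P^-$ and $P^+$ lies near the union of these pieces. Thus its first and last quarters each follow a subsegment of some piece. These subsegments cannot have color $s$, which proves the Claim.

\medskip
\noindent\textbf{Case (A).} By symmetry we may assume the colors are $t-1,t,t+1$. Let $P$ be the midpoint of an edge of $\gamma^t_{v_1}$ not of color $t$. It lies on $\gamma^t_{v_2}$ as well.

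Suppose $P$ were near a tip of a strand of color $t-1$ or $t$ in $\wF_{v_1}$, and also near a tip of a strand of color $t$ or $t+1$ in $\wF_{v_2}$. By Lemma \ref{lem:generic}(1), the two tips would have the same label. This label cannot involve color $t$, whose parameter has changed. So it involves both $t-1$ and $t+1$, which is impossible.

The Claim therefore applies at $v_1$ or at $v_2$, giving $N_{t+2}(v_1)>0$ or $N_{t-2}(v_2)>0$. The color $t+2$ commutes with $t$ and is adjacent to $t+1$, so in the first case Lemma \ref{lem:growth} gives $N_{t+1}(v_3)>0$. In the second case it gives $N_{t-1}(v_0)>0$. Both are contradictions.

\medskip
\noindent\textbf{Case (B).} We first show that at $v=v_2$ the conclusion of the Claim holds for every $P$ on $\gamma_v$. Suppose $P$ is near a tip of a strand of color $t$, where $t$ is either of the two colors. The runs of $\gamma_v^t$ are bounded, so we may replace $P$ by the midpoint of a nearby edge of $\gamma_v^t$ not of color $t$. Let $v'\in\{v_1,v_3\}$ differ from $v$ by a $t$-move. By Lemma \ref{lem:generic}(1), $P$ is far from all tips in $\wF_{v'}$, so the Claim applies at $v'$.

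A $t$-move does not change the $st$-faces. By Lemma \ref{lem:commute}, the two segments given by the Claim are joined to $\gamma^t_{v'}$ by bounded paths that are unaffected by the move. So subsegments of them are followed by $\gamma_v$, on the same sides of $P$ as before, and may be taken far from $P$.

In particular, $\gamma_v$ follows a segment in some $st$-face $\Phi$. Let $P$ be the last vertex of $\gamma_v$ within $D_0$ of $\Phi$, which exists because $\Phi$ has finitely many tiles. Let $\Phi'$ be the face just obtained for this $P$. It comes within $D_0$ of $\gamma_v$ far after $P$, so $\Phi'\neq\Phi$.

By Lemma \ref{lem:trees} and hyperbolicity, faces are uniformly quasiconvex. So a subpath of $\gamma_v$ of large length, ending at $P$, lies near both $\Phi$ and $\Phi'$. Each of these faces lies near the union of its at most $2m$ strands of color $w$. Hence two distinct strands stay near each other for a large distance, contrary to Corollary \ref{cor:hyp}(2).
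\end{proof}

\subsection{Proof of the main theorem}

Fix $M$ large enough for all the preceding lemmas. It does not depend on $p$, $d$, or $k$.

\begin{prop}\label{prop:flare}
There is $\varepsilon>0$, which may depend on all the choices made, such that for every essential simple closed curve $c$ and every $v\in\Gamma$,
\[ \ell_1(c)\,\ell_v(c)\geq\varepsilon\,2^{|v|/2}. \]
\end{prop}

\begin{proof}
There are finitely many states, so a single move changes $\ell_v(c)$ by at most a fixed factor. Take $n$ from Lemma \ref{lem:normal}, and for $1\leq j_0\leq n-6$ write $v=a_1b_1\cdots a_nb_n$ as in that lemma. Each $a_j$ commutes with $b_j$.

Starting at $a_1b_1\cdots a_{j-2}b_{j-2}b_{j-1}$, the moves $a_{j-1},a_j,a_{j+1}$, followed by $a_{j+2}$ in case (B), satisfy the hypothesis of Lemma \ref{lem:start}. So one of the two counts in that lemma is positive. If it is the last, apply Lemma \ref{lem:growth} to the successive blocks $b_la_{l+1}$, moving towards $v$. If it is the first, apply Lemma \ref{lem:growth} to the successive blocks $b_l^{-1}a_{l-1}^{-1}$, moving towards $1$. By \eqref{eq:N}, there is $\delta>0$ independent of $c$, $v$, and $j_0$ such that
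\[ \ell_1(c)\geq\delta\,2^{j_0}\qquad\text{or}\qquad \ell_v(c)\geq\delta\,2^{n-j_0}. \]

We may assume $\delta\leq1$. Take the least $j_0\geq1$ with $\delta2^{j_0}>\ell_1(c)$, so that $\ell_1(c)\geq\delta2^{j_0-1}$. If $j_0\leq n-6$, then the second alternative holds and $\ell_1(c)\ell_v(c)\geq\delta^22^{n-1}$. Otherwise $\ell_1(c)\geq\delta2^{n-6}$. Since $n\geq|v|/2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $v\in G$ we have $\ell_v(c)=\ell_1(\rho(v)^{-1}c)$. If $v\neq1$, then $v$ has infinite order, and Proposition \ref{prop:flare} shows that no nontrivial power of $\rho(v)$ fixes a curve. So $\rho$ is injective and its image is purely pseudo-Anosov.

Each element of a finite generating set of $MCG(F_1)$ changes $\ell_1$ by at most a fixed factor. Applying Proposition \ref{prop:flare} to a single curve, we see that the word length of $\rho(v)$ is bounded below by an increasing linear function of $|v|$. So $\rho(G)$ is undistorted, and it is convex cocompact by Theorem \ref{thm:BBKL}. It lies in $\hg$ by Proposition \ref{prop:handlebody}.

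It remains to realize every large genus. Choose a prime $p\equiv1\pmod{m-1}$ large enough that $M$-generic parameters exist. Since $m-1$ is odd, it is coprime to $m(5p-3)$. Given $g$, choose $0\leq k<m(5p-3)$ with
\[ g\equiv2m+k(m-1)\pmod{m(5p-3)}, \]
and define $d$ by \eqref{eq:genus}. For large $g$ we have $d>k$, as required.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Purely pseudo-Anosov subgroups}

We find the groups of Theorem \ref{thm:KL} as kernels of maps to $\Z$, using the following results.
\begin{enumerate}
\item[(i)] A hyperbolic group acting properly and cocompactly on a $\operatorname{CAT}(0)$ cube complex is virtually RFRS, by Agol \cite{Ag1,Ag2}. This applies to pentagon groups, after subdividing pentagons into squares.
\item[(ii)] Let $G$ be virtually RFRS of type $FP_n(\Q)$, with $b_i^{(2)}(G)=0$ for $i\leq n$. Then a finite index subgroup of $G$ maps onto $\Z$ with kernel of type $FP_n(\Q)$. This is due to Kielak \cite{Kie} for $n=1$, where the conclusion means finite generation, and to Fisher \cite{Fis} in general.
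\item[(iii)] If $G/H\cong\Z$ and $H$ has type $FP(\Q)$, then $\operatorname{cd}_\Q G=\operatorname{cd}_\Q H+1$, by a theorem of Fel'dman (see \cite{Bie}). A torsion-free group of rational cohomological dimension at most one is free, by Dunwoody \cite{Dun}.
\item[(iv)] If $G$ is generated by a subgroup $H$ and an element $a$ for which $H\cap aHa^{-1}$ is infinite, then $b_1^{(2)}(G)\leq b_1^{(2)}(H)$, by Peterson and Thom \cite{PT}.
\end{enumerate}

With $q_i=|A_i|$, the rational Euler characteristic of a pentagon group is
\[ \chi(\Gamma)=1-\sum_i\frac1{q_i}+\sum_i\frac1{q_iq_{i+2}}. \]
The next lemma is an instance of Dymara's computations for buildings \cite{Dym}. We include the short argument.

\begin{lemma}\label{lem:l2}
If $\chi(\Gamma)=0$, then all $\ell^2$-Betti numbers of $\Gamma$ vanish.
\end{lemma}

\begin{proof}
Since $\Gamma$ is infinite and $\chi(\Gamma)=0$, it suffices to show that the complex of Section \ref{subsec:pent} has no nonzero square-summable $2$-cycle. Such a cycle is a function $f\in\ell^2(\Gamma)$ with sum zero on every coset $vA_i$. After translating, we may suppose $f(1)\neq0$.

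Let $W$ be the pentagon group with all vertex groups of order two. Recording the colors in a shortest word defines a map of sets $\Gamma\to W$. The fiber over $w$ has size $q_w=\prod(q_i-1)$, the product being over the letters of $w$. By induction on $|w|$, the sum of $f$ over this fiber is $(-1)^{|w|}f(1)$. By Cauchy-Schwarz, $\sum_w q_w^{-1}$ is finite.

Thus the multivariable growth series $W(\mathbf t)$ converges at $t_i=1/(q_i-1)$. Putting $u_i=t_i/(1+t_i)$, we have the standard identity \cite[Chapter 17]{Dav}
\[ W(\mathbf t)\Big(1-\sum_i u_i+\sum_i u_iu_{i+2}\Big)=1. \]
After clearing denominators, it can be evaluated at this point. There $u_i=1/q_i$, so the second factor is $\chi(\Gamma)=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KL}]
(1) Let $\Gamma$ have cyclic vertex groups of orders $(q_0,\dots,q_4)=(2,8,2,6,6)$. Then $\chi(\Gamma)=1-\frac{35}{24}+\frac{11}{24}=0$. For large $g$, Theorem \ref{thm:main} realizes a torsion-free finite index subgroup $G$ as a convex cocompact subgroup of $\hg$. By Lemma \ref{lem:l2}, (i), and (ii), we may assume that $G$ maps onto $\Z$ with kernel $H$ of type $FP_2(\Q)$. As $\operatorname{cd}_\Q G\leq2$, the group $H$ has type $FP(\Q)$, and it is free by (iii).

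So $H$ is a finitely generated, free, purely pseudo-Anosov group. It is an infinite normal subgroup of infinite index in the hyperbolic group $G$. Hence it is not quasiconvex in $G$, and so it is distorted in $G$. It is then also distorted in $MCG(\bd V_g)$, and is not convex cocompact.

(2) Enlarge $A_0$ to $\Z/4$, obtaining a pentagon group $\Gamma'\geq\Gamma$ with $\chi(\Gamma')=\frac1{12}$. The new generator centralizes the infinite subgroup $A_2*A_3$, so $b_1^{(2)}(\Gamma')=0$ by (iv). As before, a torsion-free finite index subgroup of $\Gamma'$ is realized as a convex cocompact subgroup of $\hg$, and maps onto $\Z$ with finitely generated kernel. If this kernel were finitely presented, then it would be free by (iii). This would force $\chi(\Gamma')=0$.
\end{proof}

\subsection{Surface subgroups and the Morse boundary}

\begin{cor}\label{cor:surface}
For all sufficiently large $g$, there is a $V_g$-bundle over a closed orientable surface of genus at least two whose boundary is a closed $4$-manifold with hyperbolic fundamental group.
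\end{cor}

\begin{proof}
When every $A_i$ has order two, $\Gamma$ is a cocompact reflection group of the hyperbolic plane. So Theorem \ref{thm:main} gives a convex cocompact closed orientable surface subgroup of $\hg$. Take a $V_g$-bundle with this monodromy. The fundamental group of its boundary is the extension of a convex cocompact group by $\pi_1(\bd V_g)$, and is hyperbolic by Hamenst\"adt \cite{Ham}.
\end{proof}

The Morse boundary of $\hh$ is an $\omega$-Cantor space \cite{Che}, and in particular is totally disconnected. This too fails in large genus.

\begin{cor}
For all sufficiently large $g$, the Morse boundary of $\hg$ contains a Menger curve.
\end{cor}

\begin{proof}
When every $A_i$ has order three, the Gromov boundary of $\Gamma$ is a Menger curve \cite{DO}. The Gromov boundary of a stable subgroup embeds in the Morse boundary of the ambient group \cite{CH}.
\end{proof}

\section{Discussion of Low Genus}\label{sec:low}

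The genus bound in our theorems depends on the constant $M$ of Lemma \ref{lem:start}, which we have not made explicit. It is certainly large, since \eqref{eq:genus} grows linearly with the prime $p$. Our methods therefore say nothing about small $g\geq3$. In particular, we do not know whether $\mathcal H_3$ has a stable subgroup that is not virtually free, or a finitely generated, purely pseudo-Anosov subgroup that is not convex cocompact.

\end{document}
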